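\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\dm}{d_{\mathrm{m}}}
\newcommand{\ds}{d_{\mathrm{s}}}
\newcommand{\dCV}{d_{\mathrm{CV}}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hit}{hit}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Heat kernel diagonals, martingale dimension and a measurable reconstruction theorem for spectral triples}
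\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the rank of the tangent bimodule of a symmetric diffusion with the dimension read from the diagonal of its heat kernel, and we describe the case of equality. If the Hodge-Dirac operator is $n^+$-summable, the rank is at most $n$ almost everywhere and the set where it equals $n$ is a rectifiable Riemannian space. If the rank is $n$ almost everywhere, the Coulhon-Varopoulos estimate of order $n$ implies Weyl's law with the Euclidean constant. For energy measures that may be singular, we prove that $p_t(x,x)\approx t^{-d/2}$ forces the martingale dimension to be at most $\max\{1,d\}$. For $d>2$, equality holds exactly when the space has a Riemannian part of dimension $d$. No metric, curvature bound, Harnack inequality or off-diagonal estimate is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

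Let $T_t=\e^{-tA}$ be the semigroup of a symmetric diffusion on a measure space $(\Omega,\mu)$, with heat kernel $p_t$. By a theorem of Cipriani and Sauvageot \cite{CiS03}, we have $A=\partial^*\partial$ for a closed derivation $\partial$ with values in a Hilbert bimodule $\mathcal{H}$, the tangent bimodule. The Hodge-Dirac operator
\[
D=\begin{bmatrix}0&\partial^*\\ \partial&0\end{bmatrix}
\]
then makes the diffusion an object of noncommutative geometry. Arhancet \cite{Arh22} compares two dimensions of this object. The spectral dimension $\ds$ is the infimum of the numbers $d$ for which $|D|^{-1}$ lies in the weak Schatten class $S^{d,\infty}$. The local Coulhon-Varopoulos dimension $\dCV$ is the infimum of the numbers $d$ for which
\begin{equation}\label{CV}
\norm{T_t}_{\L^1\to\L^\infty}\lesssim t^{-d/2},\qquad 0<t\leq1.
\end{equation}
For finite $\mu$, he shows that $\ds\leq\dCV$ and that the inequality can be strict.

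These numbers are analytic, but the same data also contain a geometric dimension. The bimodule $\mathcal{H}$ is a measurable field of Hilbert spaces \cite{HRT13}, and its fibre at $x$ has a dimension $r(x)$, which we call the rank. We write $\Omega_n=\{r=n\}$. By \cite{Hin10}, the essential supremum of $r$ with respect to the energy measures is the martingale dimension $\dm$, the number of martingales needed to represent the noise of the diffusion. On a compact manifold the three dimensions agree. On the Sierpi\'nski gasket, $\dm=1<\ds$ by \cite{Kus89}.

Two questions arise. Does the heat kernel bound the rank? If the bound is attained, is the space Riemannian, with a volume that can be read from the spectrum? The first goes back to Hino \cite{Hin13}. The second is a measurable form of the reconstruction problem of Connes \cite{Con13}. We answer both using only the diagonal of the heat kernel. The precise setting is given in Section \ref{sec-prelim}. A rectifiable Riemannian space is, up to a null set, a countable union of injective measurable charts in which $\mu$ is equivalent to the Lebesgue measure and the energy is that of a Riemannian metric (Definition \ref{def-rect}).

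\begin{thm}\label{main1}
Suppose that $\mu$ is finite and let $n\geq1$ be an integer.
\begin{enumerate}
\item Suppose that $\tr T_t\lesssim t^{-n/2}$ for $0<t\leq1$, that is, $A$ has compact resolvent and $|D|^{-1}\in S^{n,\infty}$. Then $r\leq n$ $\mu$-almost everywhere, $\Omega_n$ is a rectifiable Riemannian space of dimension $n$, and
\[
\vol(\Omega_n)\leq\liminf_{t\to0}(4\pi t)^{n/2}\tr T_t.
\]
\item If \eqref{CV} holds with $d=n$, then $(4\pi t)^{n/2}p_t(x,x)\to\frac{\mathrm{d}\vol}{\mathrm{d}\mu}(x)$ as $t\to0$, for $\mu$-almost every $x\in\Omega_n$.
\item If in addition $r=n$ $\mu$-almost everywhere, then $(4\pi t)^{n/2}\tr(gT_t)\to\int g\,\mathrm{d}\vol$ for every $g\in\L^\infty(\mu)$, and the eigenvalue counting function of $A$ satisfies Weyl's law
\[
N(\lambda)\sim c_n\vol(\Omega)\lambda^{n/2},\qquad c_n=\frac{1}{(4\pi)^{n/2}\Gamma(1+n/2)}.
\]
In particular, every Dixmier trace of $|D|^{-n}$ equals $2c_n\vol(\Omega)$.
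\end{enumerate}
\end{thm}

Behind this result lies a sharp pointwise lower bound for $p_t(x,x)$ which requires no estimate at all (Theorem \ref{thm-vol}). We also give a necessary and sufficient condition for Weyl's law (Theorem \ref{thm-weyl}).

On fractals the energy measures are often singular with respect to $\mu$, and a statement valid $\mu$-almost everywhere says nothing about $\dm$. Our second main result covers this situation.

\begin{thm}\label{main2}
Suppose that $p_t(x,x)\approx t^{-d/2}$ for some $d>0$, uniformly in $x$ and $0<t\leq1$.
\begin{enumerate}
\item We have $\dm\leq\max\{1,d\}$.
\item Let $d>2$. Then $\dm=d$ if and only if $d$ is an integer and $\Omega$ contains a rectifiable Riemannian space of dimension $d$ and of positive measure. In that case all energy measures are absolutely continuous on $\Omega_d$, this set is a rectifiable Riemannian space, and $(4\pi t)^{d/2}p_t(x,x)\to\frac{\mathrm{d}\vol}{\mathrm{d}\mu}(x)$ almost everywhere on it.
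\end{enumerate}
\end{thm}

The first part does not need a power law: $\dm\leq\max\{1,\dCV\}$ as soon as the values of $p_t(x,x)$ at different points are comparable (Corollary \ref{cor-hom}). The lower bound on $p_t(x,x)$ cannot simply be dropped, since there are diffusions with $\ds=0$, $\dCV\leq2$ and $\dm$ arbitrarily large (Proposition \ref{prop-ex}).

Let us describe the closest earlier work. Hino \cite{Hin13} proved $\dm\leq\ds$ for a class of self-similar fractals and conjectured that it holds more generally. Eriksson-Bique and Murugan \cite{EBM25} deduced the finiteness of $\dm$ under sub-Gaussian estimates from their solution of the energy image density conjecture; see also \cite{EBM26}. Chen and Murugan \cite{ChM26} recently proved Hino's inequality under sub-Gaussian heat kernel estimates. Thus the first part of Theorem \ref{main2} is known in that setting. What is new in it is that the metric and all off-diagonal information can be discarded.

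Under two-sided Gaussian estimates, $\dm$ is Cheeger's analytic dimension \cite{Mur24}, and spaces of maximal analytic dimension are studied in \cite{Dav15} and \cite{BaL17}. Weyl's law is known for nonsmooth elliptic operators \cite{BiS72} and for many spaces with a lower Ricci bound \cite{AHT18}, \cite{ZhZ19}, although it can fail on such spaces \cite{DHPW23}. All these results start from a given geometry. The theorem of Connes \cite{Con13} does produce a geometry, indeed a smooth manifold, but it assumes regularity, finiteness and orientability of the triple. Our conclusion is only measurable, and none of these axioms is needed.

Three ideas in the proofs come from elsewhere. The passage from a weak $\L^1$ estimate to convergence in total variation (Lemma \ref{lem-TV}) is due to Allard \cite{All86} and to De Philippis and Rindler \cite{DPR16}. Controlling the multiplicity of a chart by summability is an idea of Connes \cite{Con13}, who uses Voiculescu's obstruction \cite{Voi79}. Playing Euclidean capacities against the Sobolev inequality is Hino's strategy \cite{Hin13}. The main new tools are an intrinsic formula for the volume (Theorem \ref{thm-vol}) and an exact identity comparing two clocks of the diffusion (Lemma \ref{lem-clock}). This identity makes Harnack inequalities unnecessary.

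\paragraph{Structure of the paper}
Section \ref{sec-prelim} fixes the setting. In Section \ref{sec-LLT} we prove a local limit theorem for symmetric diffusions. In Section \ref{sec-vol} we construct the volume and prove Theorem \ref{main1}. Sections \ref{sec-ineq} and \ref{sec-eq} contain the two parts of Theorem \ref{main2}. Section \ref{sec-ex} discusses examples, and Section \ref{sec-open} lists some open questions.

\section{Preliminaries}\label{sec-prelim}

\paragraph{Symmetric diffusions}
Throughout, $\Omega$ is a locally compact separable metrizable space, $\mu$ is a Radon measure with full support, and $(\cE,\cF)$ is a strongly local regular Dirichlet form on $\L^2(\mu)$. Our reference is \cite{FOT11}. We denote by $(X_t,\P_x)$ the associated diffusion and by $\zeta$ its lifetime.

We assume that the diffusion has a heat kernel. This means that, outside a properly exceptional set, there is a jointly measurable symmetric function $p_t(x,y)$ with $\P_x(X_t\in\mathrm{d}y)=p_t(x,y)\d\mu(y)$ which satisfies the Chapman-Kolmogorov equation at every point. This is automatic under \eqref{CV}, see \cite[Theorem 3.1]{BBCK09} and \cite{GrT12}. All pointwise statements concern points outside the exceptional set.

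The function $p_t(x,x)=\norm{p_{t/2}(x,\cdot)}_2^2$ is non-increasing in $t$. We have $p_t(x,y)^2\leq p_t(x,x)p_t(y,y)$ and $\tr T_t=\int p_t(x,x)\d\mu(x)$. Setting $\Phi(t)=\sup_xp_t(x,x)$, we also have
\[
\norm{T_t}_{\L^1\to\L^\infty}\leq\Phi(t)\leq\norm{T_{t/2}}_{\L^1\to\L^\infty}.
\]
For $d>2$, Varopoulos \cite{Var85} showed that \eqref{CV} is equivalent to
\begin{equation}\label{Sob}
\norm{g}_{2d/(d-2)}^2\lesssim\cE(g,g)+\norm{g}_2^2,\qquad g\in\cF.
\end{equation}
The non-zero eigenvalues of $|D|$ are the square roots of those of $A$, with doubled multiplicities. For this fact, the equivalence stated in the first part of Theorem \ref{main1}, and Karamata's theorem, see \cite[Sections 2 and 4]{Arh22}.

\paragraph{Energy measures and rank}
We normalize the energy measures by $\Gamma(f,g)(\Omega)=\cE(f,g)$. They charge no set of zero capacity and satisfy the Leibniz and chain rules. Let $\nu$ be a finite minimal energy dominant measure \cite{Hin10}: a Borel set is $\nu$-null if and only if it is null for all energy measures. Put $\bar\mu=\mu+\nu$.

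Let $\sD$ be the space of functions $x\mapsto\E_x\int_0^\infty\e^{-t}g(X_t)\d t$, where $g$ is continuous with compact support. It is dense in $\cF$. Every $f\in\sD$ is bounded and quasi-continuous, and $Af\in\L^1\cap\L^\infty$.

For $f\in\cF^n$, let $\Omega(f)$ be the set where the matrix $(\mathrm{d}\Gamma(f_i,f_j)/\mathrm{d}\bar\mu)$ is invertible. Fix a sequence in $\sD$ which is dense in $\cF$. The rank $r$ is defined by letting $\{r\geq n\}$ be the union of the countably many sets $\Omega(f)$, where $f$ is an $n$-tuple from this sequence. The densities depend continuously in $\L^1(\bar\mu)$ on the functions, so $\Omega(f)\subset\{r\geq n\}$ up to a $\bar\mu$-null set for every $f\in\cF^n$. By \cite[Theorem 3.4]{Hin10}, $\dm$ is the $\nu$-essential supremum of $r$.

\paragraph{Additive functionals}
We use the following facts from \cite[Chapters 5 and 6]{FOT11}. A Radon measure $\sigma$ which charges no set of zero capacity corresponds to a unique positive continuous additive functional $B$. The measure $g\sigma$ corresponds to $\int g(X)\d B$, and $\mu$ corresponds to $t\wedge\zeta$. The process $X$, killed at a constant rate and then time-changed by the inverse of $B$, is $\sigma$-symmetric \cite[Theorem 6.2.1]{FOT11}. For $f\in\sD$,
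\[
M^f_t=f(X_t)-f(X_0)+\int_0^tAf(X_u)\d u
\]
is a continuous square integrable martingale, constant after $\zeta$. The bracket $\langle M^f,M^g\rangle$ corresponds to $2\Gamma(f,g)$.

\paragraph{Rectifiable Riemannian spaces}
For $f\in\sD^n$, let $\gamma_f$ be the matrix of the densities, with respect to $\mu$, of the absolutely continuous parts of the measures $\Gamma(f_i,f_j)$. Up to a $\mu$-null set, $\Omega(f)=\{\det\gamma_f>0\}$.

\begin{defi}\label{def-rect}
A chart of dimension $n$ is a pair $(E,f)$, where $f\in\sD^n$ and $E$ is a Borel subset of $\Omega_n\cap\Omega(f)$, with the following properties.
\begin{enumerate}
\item The map $f$ is injective on $E$, and $f_*(\mu|_E)$ is equivalent to the Lebesgue measure on $f(E)$.
\item For every $g\in\sD$, the function $\tilde g=g\circ(f|_E)^{-1}$ is approximately differentiable almost everywhere, and $\gamma_g=\langle\gamma_f\nabla\tilde g\circ f,\nabla\tilde g\circ f\rangle$ almost everywhere on $E$.
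\end{enumerate}
A rectifiable Riemannian space of dimension $n$ is a set which is, up to a $\mu$-null set, a countable union of such charts.
\end{defi}

By the second property, transition maps are approximately differentiable and $\gamma_f^{-1}$ transforms as a metric tensor. The volume $\vol$ is the measure given in each chart by $(\det\gamma_f)^{-1/2}\d z$. Its independence of the chart is part of Theorem \ref{thm-vol}.

\section{A local limit theorem}\label{sec-LLT}

For $\varphi\in\L^1(0,\infty)$ and $z\in\R^n$, we put
\[
G_\varphi(z)=\int_0^\infty\varphi(v)(4\pi v)^{-n/2}\e^{-|z|^2/4v}\d v.
\]
Measures are equipped with the total variation norm.

\begin{lemma}\label{lem-TV}
Let $Y^k=M^k+V^k$ be continuous semimartingales in $\R^n$ starting from $0$, where $M^k$ is a local martingale and $V^k$ has finite variation. Let $e^k_L$ be the sum of the variations on $[0,L]$ of $V^k$ and of the processes $\langle M^{k,i},M^{k,j}\rangle_v-2\delta_{ij}v$. Suppose that $e^k_L\to0$ in probability for every $L$. Then for every $\varphi\in\L^1(0,\infty)$,
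\[
\norm{\int_0^\infty\varphi(v)\P(Y_v^k\in\cdot)\d v-G_\varphi\d z}\to0.
\]
\end{lemma}

\begin{proof}
Both terms depend contractively on $\varphi$, and exponentials span a dense subspace of $\L^1(0,\infty)$. So we may take $\varphi(v)=\e^{-\lambda v}$. Then $G=G_\varphi$ is the fundamental solution of $\lambda-\Delta$, and $G$ and $\nabla G$ are integrable.

Choose $\varepsilon_k\to0$ so slowly that $\sigma_k=\inf\{v:e_v^k\geq\varepsilon_k\}$ tends to infinity in probability. It suffices to treat the measure $\pi_k=\E\int_0^{\sigma_k}\e^{-\lambda v}\delta_{Y^k_v}\d v$. Apply It\^o's formula to $\e^{-\lambda v}w(Y_v^k)$ up to time $\sigma_k$, for a Schwartz function $w$. This gives
\[
(\lambda-\Delta)\pi_k=\delta_0-\eta_k-\operatorname{div}\beta_k+\sum_{i,j}\partial_i\partial_j\beta_k^{ij}.
\]
Here $\eta_k=\E[\e^{-\lambda\sigma_k}\delta_{Y^k_{\sigma_k}}]$, while $\beta_k$ and $\beta_k^{ij}$ are obtained by integrating $\e^{-\lambda v}\delta_{Y^k_v}$ against $\mathrm{d}V^k$ and $\frac12\mathrm{d}(\langle M^{k,i},M^{k,j}\rangle-2\delta_{ij}v)$ up to $\sigma_k$ and taking expectations. The sum $\varepsilon'_k$ of the norms of these measures tends to $0$.

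Let $m_\delta$ be a mollifier. The operators $\partial_i\partial_j(\lambda-\Delta)^{-1}$ are of weak type $(1,1)$ by the Mikhlin-H\"ormander theorem. Hence $\pi_k*m_\delta-G*m_\delta=U+U'$, where $\norm{U}_1\lesssim\varepsilon_k'$ and $|\{|U'|>\alpha\}|\leq c\varepsilon_k'/\alpha$ for all $\alpha>0$, uniformly in $\delta$. Since $\pi_k\geq0$,
\[
(G*m_\delta-\pi_k*m_\delta)_+\leq|U|+|G*m_\delta-G|+\min\{G,|U'|\}.
\]
The mass of $\pi_k$ is at most $1/\lambda=\int G$. So $\norm{\pi_k*m_\delta-G*m_\delta}_1$ is at most twice the integral of the left-hand side. Letting $\delta\to0$, we obtain
\[
\norm{\pi_k-G\d z}\lesssim\varepsilon_k'+\int\min\{G,\alpha\}+\sup\Big\{\int_BG:|B|\leq c\varepsilon_k'/\alpha\Big\}.
\]
Let $k\to\infty$ and then $\alpha\to0$.
\end{proof}

\paragraph{Two clocks}
Fix $f\in\sD^n$ and write $M=(M^{f_1},\ldots,M^{f_n})$. A clock is one of the following two pairs, each made of a measure $\omega$ and its additive functional $C$. The \emph{natural clock} is $\omega=\mu$, $C_t=t\wedge\zeta$. The \emph{energy clock} is
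\[
\omega=\sum_i\Gamma(f_i,f_i)+h\mu,\qquad C_t=\frac12\sum_i\langle M^{f_i}\rangle_t+\int_0^th(X_u)\d u,
\]
where $h>0$ is a bounded integrable function with $h\geq|Af|$. For the energy clock, $\omega$ is finite and is equivalent to $\bar\mu$ on $\Omega(f)$. In both cases $C$ is finite, and strictly increasing on $[0,\zeta)$. We put $\tau_v=\inf\{t:C_t>v\}$.

The next lemma is a classical form of Lebesgue's theorem for additive functionals.

\begin{lemma}\label{lem-diff}
Let $\sigma$ be a Radon measure charging no set of zero capacity, with additive functional $B$. Let $g$ be the density of its absolutely continuous part with respect to $\omega$. For $\omega$-almost every $x$, the variation of $B-g(x)C$ on $[0,t]$ is $o(C_t)$ as $t\to0$, $\P_x$-almost surely.
\end{lemma}

\begin{proof}
Let $N$ be an $\omega$-null set carrying the singular part of $\sigma$. Then $\mathrm{d}B=g(X)\d C+1_N(X)\d B$ and $1_N(X)\d C=0$. So this is the Lebesgue decomposition of $\mathrm{d}B$ with respect to $\mathrm{d}C$, path by path. By Lebesgue's differentiation theorem, for almost every $v<C_\infty$ the path shifted by $\tau_v$ has the stated property.

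Let $\psi(x)$ be the $\P_x$-probability that the property fails. The strong Markov property and Fubini's theorem give $\E_x\int_0^\infty\psi(X_u)\d C_u=0$ for quasi-every $x$. Hence $\psi\omega=0$.
\end{proof}

Let $\gamma$ be the matrix of the densities of the absolutely continuous parts of the $\Gamma(f_i,f_j)$ with respect to $\omega$. For $x$ with $\det\gamma(x)>0$ and $s>0$, we put
\[
Z_s(y)=(s\gamma(x))^{-1/2}(f(y)-f(x)),\qquad
Y^s_v=(s\gamma(x))^{-1/2}\Big(M_{\tau_{sv}}-\int_0^{\tau_{sv}}Af(X_u)\d u\Big).
\]
Under $\P_x$, the process $Y^s$ is a continuous semimartingale, constant for $sv\geq C_\infty$, and
\begin{equation}\label{YZ}
Z_s(X_t)=Y^s_{C_t/s},\qquad t<\zeta.
\end{equation}

\begin{prop}\label{prop-LLT}
For either clock and $\omega$-almost every $x\in\Omega(f)$, the processes $Y^s$ satisfy under $\P_x$ the hypothesis of Lemma \ref{lem-TV} as $s\to0$.
\end{prop}

\begin{proof}
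Apply Lemma \ref{lem-diff} to the positive and negative parts of the measures $\Gamma(f_i,f_j)$, and to $|Af|\mu$. Almost surely, $C_\infty>Ls$ for small $s$, the bracket error of $Y^s$ on $[0,L]$ is $o(1)$, and the variation of its drift is $O(\sqrt s)$.
\end{proof}

\section{Riemannian volume and Weyl's law}\label{sec-vol}

In this section we use the natural clock, so $\gamma=\gamma_f$, and null sets refer to $\mu$. Fix $n\geq1$ and $\eta>0$. Let $\varphi$ be the uniform probability density on $[\frac12,\frac{1+\eta}{2}]$. Put $G=G_\varphi$ and $q_t(x,y)=\int\varphi(v)p_{tv}(x,y)\d v$. By the Chapman-Kolmogorov equation,
\begin{equation}\label{sandwich}
p_{(1+\eta)t}(x,x)\leq\int q_t(x,y)^2\d\mu(y)\leq p_t(x,x),\qquad
(4\pi(1+\eta))^{-n/2}\leq\int G^2\leq(4\pi)^{-n/2}.
\end{equation}
Let $f\in\sD^n$ and let $E\subset\Omega(f)$ be a Borel set. Lemma \ref{lem-diff} for $1_E\mu$ shows that $\int_Eq_t(x,y)\d\mu(y)\to1$ for almost every $x\in E$. Together with Proposition \ref{prop-LLT} and \eqref{YZ}, this gives
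\begin{equation}\label{TVE}
\norm{(Z_t)_*\big(1_Eq_t(x,\cdot)\mu\big)-G\d z}\to0\qquad\text{for almost every }x\in E.
\end{equation}
If $f$ maps $E$ into a Lebesgue-null set, the two measures in \eqref{TVE} are mutually singular, and so $\mu(E)=0$. Hence $f_*(\mu|_{\Omega(f)})$ is absolutely continuous. This is a special case of the main theorem of \cite{EBM25}.

If $\mu(E)<\infty$, we denote by $\theta_E$ the density of $f_*(\mu|_E)$, and we put
\[
J(x)=\sqrt{\det\gamma_f(x)},\qquad\rho_E(x)=\frac{1}{J(x)\theta_E(f(x))}.
\]
We have $0<\rho_E<\infty$ almost everywhere on $E$.

Convergence in total variation does not control the $\L^2$-norm of $q_t$, so we truncate the square. For $K>0$, let $\psi_K(b)=b^2$ if $0\leq b\leq K$ and $\psi_K(b)=2Kb-K^2$ if $b\geq K$. This function is convex and $\psi_K(b)\leq\min\{b^2,2Kb\}$. We put
\[
I_K(t,x)=t^{-n/2}\int\psi_K\big(t^{n/2}q_t(x,y)\big)\d\mu(y),\qquad
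\Psi_K(a)=\frac1a\int_{\R^n}\psi_K(aG)\d z.
\]
Note that $I_K$ does not involve $f$ and that $I_K\leq2K$. The function $\Psi_K$ is continuous and strictly increasing on $(0,\infty]$, with $\Psi_K(\infty)=2K$. Moreover $\Psi_K(a)$ increases to $a\int G^2$ as $K\to\infty$.

\begin{lemma}\label{lem-Jensen}
If $\mu(E)<\infty$, then $\liminf_{t\to0}I_K(t,x)\geq\Psi_K(\rho_E(x))$ for almost every $x\in E$. If $f$ is injective on $E$, then $I_K(t,x)\to\Psi_K(\rho_E(x))$ for almost every $x\in E$.
\end{lemma}

\begin{proof}
The measure $(Z_t)_*(\mu|_E)$ has density $t^{n/2}w_t$, where
\[
w_t(z)=J(x)\,\theta_E\big(f(x)+(t\gamma(x))^{1/2}z\big).
\]
For almost every $x\in E$, the point $f(x)$ is a Lebesgue point of $\theta_E$, and then $w_t\to1/\rho_E(x)$ in $\L^1_{\mathrm{loc}}$. Let $k_t$ be the density of the first measure in \eqref{TVE}, so that $k_t\to G$ in $\L^1$.

Under $\mu|_E$, the conditional expectation of $t^{n/2}q_t(x,\cdot)$ given $Z_t$ is $(k_t/w_t)\circ Z_t$. By Jensen's inequality,
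\[
t^{-n/2}\int_E\psi_K\big(t^{n/2}q_t(x,y)\big)\d\mu(y)\geq\int_{\R^n}w_t\,\psi_K(k_t/w_t)\d z.
\]
Equality holds if $f$ is injective on $E$, since $Z_t$ then generates the Borel $\sigma$-algebra of $E$. The integrand on the right is at most $2Kk_t$ and converges locally in measure. So the integral tends to $\Psi_K(\rho_E(x))$ by Vitali's theorem. Finally, the contribution of $\Omega\setminus E$ to $I_K$ is at most $2K\int_{\Omega\setminus E}q_t(x,y)\d\mu(y)$, which tends to $0$.
\end{proof}

\begin{thm}\label{thm-vol}
There is a measurable function $\rho\colon\{r\geq n\}\to(0,\infty]$ with the following properties.
\begin{enumerate}
\item For all $\eta$ and $K$, we have $I_K(t,x)\to\Psi_K(\rho(x))$ almost everywhere on $\{r\geq n\}$.
\item We have $\liminf_{t\to0}(4\pi t)^{n/2}p_t(x,x)\geq\rho(x)$ almost everywhere on $\{r\geq n\}$.
\item The set $\Omega_n\cap\{\rho<\infty\}$ is a rectifiable Riemannian space, and $\vol=\rho\mu$ in every chart.
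\item If \eqref{CV} holds with $d=n$, then $(4\pi t)^{n/2}p_t(x,x)\to\rho(x)<\infty$ almost everywhere on $\{r\geq n\}$.
\end{enumerate}
\end{thm}

\begin{proof}
1. Let $f\in\sD^n$ and let $E_0\subset\Omega(f)$ have finite measure. Disintegrate $\mu|_{E_0}=\int\mu_z\d z$, where $\mu_z$ is a finite measure carried by $f^{-1}(z)$. Then $\theta_E(z)=\mu_z(E)$ for $E\subset E_0$. Put
\[
\alpha(x)=\mu_{f(x)}(\{x\}),\qquad\rho(x)=\frac{1}{J(x)\alpha(x)}\in(0,\infty].
\]
Choose an increasing sequence of finite Borel partitions of $E_0$ which separates points. Let $E_j(x)$ be the cell containing $x$ in the $j$-th partition. Then $\mu_{f(x)}(E_j(x))$ decreases to $\alpha(x)$. Applying Lemma \ref{lem-Jensen} to all the cells, we get $\liminf I_K(t,x)\geq\Psi_K(\rho(x))$ almost everywhere on $E_0$. Since $I_K\leq2K$, this proves the claim on $\{\alpha=0\}$.

For each cell $E$, consider $F=\{x\in E:2\alpha(x)>\mu_{f(x)}(E)\}$. The map $f$ is injective on $F$, because a measure cannot have two atoms each carrying more than half of its mass. We have $\rho_F=\rho$ on $F$, and the countably many sets $F$ cover $\{\alpha>0\}$. So the second part of Lemma \ref{lem-Jensen} proves the claim on $\{\alpha>0\}$.

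Since $\Psi_K$ is injective and $I_K$ does not involve $f$, the function $\rho$ does not depend on $(f,E_0)$, up to null sets. Countably many sets $E_0$ cover $\{r\geq n\}$, so $\rho$ is defined on this set.

2. By \eqref{sandwich}, we have $t^{n/2}p_t(x,x)\geq I_K(t,x)$. Let $t\to0$, then $K\to\infty$ and $\eta\to0$ along sequences.

3. If $f$ is injective on a set $F\subset\Omega(f)$ of finite measure, then $\rho=\rho_F$ on $F$ by Lemma \ref{lem-Jensen}. This says precisely that $f_*(\rho\mu|_F)=(\det\gamma_f)^{-1/2}\d z$ on $f(F)$, after removing from $F$ the null set where $\theta_F\circ f=0$. So $\vol=\rho\mu$ in every chart.

By the first step, $\Omega_n\cap\{\rho<\infty\}$ is almost covered by countably many such sets $F\subset\Omega_n$. They have the first property of Definition \ref{def-rect}, and it remains to check the second.

Let $g\in\sD$. Almost everywhere on $F$, the matrix $\gamma_{(f,g)}$ of size $n+1$ is singular while $\gamma_f$ is invertible. Hence there is $a(x)\in\R^n$ such that $(-a(x),1)$ lies in the kernel of $\gamma_{(f,g)}(x)$, and then $\gamma_g=\langle\gamma_fa,a\rangle$. Fix a typical point $x\in F$ and put
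\[
U(y)=g(y)-g(x)-a(x)\cdot(f(y)-f(x)).
\]
By Lemma \ref{lem-diff}, the bracket of $M^g-a(x)\cdot M$ at time $t$ is $o(t)$, $\P_x$-almost surely. The drift of $U(X_t)$ is $O(t)$. Therefore $t^{-1/2}\sup_{u\leq Lt}|U(X_u)|\to0$ in probability for every $L$.

Consequently, for each $\varepsilon>0$, the set $F_t=\{y\in F:|U(y)|>\varepsilon\sqrt t\}$ satisfies $\int_{F_t}q_t(x,y)\d\mu(y)\to0$. By injectivity and \eqref{TVE}, we get $\int_{Z_t(F_t)}G\to0$. Since $G$ is bounded below on balls, $|Z_t(F_t)\cap B|\to0$ for every ball $B$. Moreover $f(x)$ is a density point of $f(F)$. This means that $g\circ(f|_F)^{-1}$ is approximately differentiable at $f(x)$, with gradient $a(x)$.

4. The second part shows that $\rho<\infty$. There is $K$ such that $t^{n/2}q_t\leq K$ for $t\leq1$. Then $I_K(t,x)=t^{n/2}\int q_t(x,y)^2\d\mu(y)$. By \eqref{sandwich} and the first part,
\[
\limsup_{t\to0}t^{n/2}p_{(1+\eta)t}(x,x)\leq\Psi_K(\rho(x))\leq(4\pi)^{-n/2}\rho(x).
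\]
Let $\eta\to0$ and use the second part again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Theorem \ref{thm-vol} and Fatou's lemma give
\begin{equation}\label{Fatou}
\int_{\{r\geq n\}}\rho\d\mu\leq\liminf_{t\to0}(4\pi t)^{n/2}\tr T_t.
\end{equation}
If $\tr T_t\lesssim t^{-n/2}$, the same inequality for $n+1$ shows that $\mu(\{r\geq n+1\})=0$, and \eqref{Fatou} shows that $\rho<\infty$ almost everywhere on $\Omega_n$. The first two parts now follow from Theorem \ref{thm-vol}. The third follows by dominated convergence and Karamata's theorem. In particular the $j$-th eigenvalue of $|D|^{-n}$ is asymptotic to $2c_n\vol(\Omega)/j$, which gives the Dixmier trace.
\end{proof}

Inequality \eqref{Fatou} also shows that $r\leq d$ almost everywhere whenever $\tr T_t\lesssim t^{-d/2}$ for a real number $d$. So if $A$ has compact resolvent and the energy measures are absolutely continuous, then $\dm\leq\ds$.

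The uniform bound \eqref{CV} is not necessary for Weyl's law. The exact condition is the following. It is modelled on the criterion obtained in \cite{AHT18} under a lower Ricci bound.

\begin{thm}\label{thm-weyl}
Suppose that $\mu$ is finite and that $r=n$ almost everywhere. Put $\rho_t(x)=(4\pi t)^{n/2}p_t(x,x)$. The following are equivalent.
\begin{enumerate}
\item $\Omega$ is a rectifiable Riemannian space of finite volume and $N(\lambda)\sim c_n\vol(\Omega)\lambda^{n/2}$.
\item The functions $\rho_t$ converge in $\L^1(\mu)$ as $t\to0$.
\item $\lim_{K\to\infty}\limsup_{t\to0}\int_{\{\rho_t>K\}}\rho_t\d\mu=0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Karamata's theorem and Theorem \ref{thm-vol}, the first assertion means that $\int\rho_t\d\mu\to\int\rho\d\mu<\infty$. Since $\liminf\rho_t\geq\rho$, it implies the second by Scheff\'e's lemma. The second clearly implies the third.

Assume the third. Then $\int\rho\d\mu<\infty$ by \eqref{Fatou}. Let $B_t=\{x:t^{n/2}p_{t/2}(x,x)>K\}$. If $t^{n/2}q_t(x,y)>K$, then $x$ or $y$ belongs to $B_t$. By the symmetry of $q_t$ and \eqref{sandwich},
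\[
t^{n/2}\tr T_{(1+\eta)t}\leq t^{n/2}\iint q_t^2\d\mu\d\mu\leq\int I_K(t,x)\d\mu(x)+2\int_{B_t}t^{n/2}p_{t/2}(x,x)\d\mu(x).
\]
By bounded convergence, the first term on the right tends to $\int\Psi_K(\rho)\d\mu\leq(4\pi)^{-n/2}\int\rho\d\mu$. Letting $K\to\infty$ and then $\eta\to0$, we get $\limsup\int\rho_t\d\mu\leq\int\rho\d\mu$. We conclude with \eqref{Fatou}.
\end{proof}

\section{Martingale dimension and local Coulhon-Varopoulos dimension}\label{sec-ineq}

We now fix $f\in\sD^n$ and use the energy clock. The matrix $\gamma$ is then bounded. Writing $\mu=\ell\omega$, we have $\mathrm{d}u=\ell(X_u)\d C_u$ on $[0,\zeta)$ and $\ell|Af|\leq1$. Let $\xi$ be an exponential variable of mean $1$, independent of $X$, and put
\[
R_t(x,F)=\P_x(X_{t\xi}\in F).
\]

The heat kernel describes the process in natural time, whereas $f(X)$ looks Brownian in energy time. The two clocks may be mutually singular. Nevertheless, the next lemma shows that the law of $C_{t\xi}$ is concentrated at a single scale, for every diffusion.

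\begin{lemma}\label{lem-clock}
For $t>0$, let $u_s(x)=\P_x(C_{t\xi}>s)$. Then
\begin{equation}\label{identity}
\int_\Omega\int_0^\infty u_s(x)(1-u_s(x))\frac{\mathrm{d}s}{s}\d\omega(x)=\omega(\Omega)\log2.
\end{equation}
Consequently, let $t_k\to0$. For $\omega$-almost every $x$ there is a subsequence with the following property: for every $\kappa\in(0,1)$ there are $L$ and numbers $s_k\to0$ such that
\begin{equation}\label{tight}
\P_x(s_k\leq C_{t_k\xi}\leq Ls_k)\geq1-\kappa/2.
\end{equation}
\end{lemma}

\begin{proof}
The operators $Q_sg(x)=\E_x[g(X_{\tau_s});\tau_s<t\xi]$ form an $\omega$-symmetric semigroup, and $u_s=Q_s1$. Since $\omega$ is finite, we get $\int u_s^2\d\omega=\int u_{2s}\d\omega$. Hence the left-hand side of \eqref{identity} equals
\[
\int_\Omega\int_0^\infty(u_s-u_{2s})\frac{\mathrm{d}s}{s}\d\omega
=\int_\Omega\E_x\Big[\int_{C_{t\xi}/2}^{C_{t\xi}}\frac{\mathrm{d}s}{s}\Big]\d\omega(x)=\omega(\Omega)\log2,
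\]
because $0<C_{t\xi}<\infty$ almost surely.

By Fatou's lemma, for $\omega$-almost every $x$ the inner integral in \eqref{identity} is bounded by some number $H$ along a subsequence of $(t_k)$. Let $\varepsilon=\kappa/4$, and put $s_k=\sup\{s:u_s(x)\geq1-\varepsilon\}$ and $s_k'=\inf\{s:u_s(x)\leq\varepsilon\}$. Between these two numbers we have $u_s(1-u_s)\geq\varepsilon/2$, so $\log(s_k'/s_k)\leq2H/\varepsilon$. This gives \eqref{tight}. Finally $s_k\to0$, since $C_{t_k\xi}\to0$ in probability.
\end{proof}

\paragraph{Hitting estimates}
Fix a point $x\in\Omega(f)$ for which Proposition \ref{prop-LLT} and Lemma \ref{lem-clock} hold. Fix $\kappa$, and pass to the subsequence. We write $t,s,Y,Z$ for $t_k,s_k,Y^{s_k},Z_{s_k}$. Implicit constants may depend on $x$ and $\kappa$, but not on $k$ or on the cubes considered below. Define
\[
\Pi(F)=\E_x\big[\e^{-C_{t\xi}/s};\ C_{t\xi}\geq s,\ X_{t\xi}\in F\big],\qquad
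\theta=\int_{1/2}^\infty\e^{-v}\P_x(Y_v\in\cdot)\d v.
\]
By \eqref{tight},
\begin{equation}\label{mass}
R_t(x,S)\geq\kappa\quad\Longrightarrow\quad\Pi(S)\geq\e^{-L}\kappa/2.
\end{equation}
By Lemma \ref{lem-TV}, there is a \emph{bounded} function $G_*$ such that
\begin{equation}\label{thetaTV}
\norm{\theta-G_*\d z}\to0.
\end{equation}
For a cube $Q\subset\R^n$, let $v_Q=\inf\{v\geq1:Y_v\in\overline Q\}$ and $\hit(Q)=\E_x[\e^{-v_Q}]$. We denote by $3Q$ the concentric cube with three times the side.

\begin{lemma}\label{lem-hit}
Let $Q$ be a cube of side $\delta\leq1$.
\begin{enumerate}
\item For every Borel set $F\subset Z^{-1}(Q)$, we have $\Pi(F)\leq\hit(Q)\sup_{y\in F}R_t(y,F)$.
\item We have $\hit(Q)\lesssim\delta^{-2}\theta(3Q)$.
\item If $n=2$ and $\delta\leq1/4$, then $\limsup_k\sup_Q\hit(Q)\lesssim1/\log(1/\delta)$, the supremum being over all cubes of side $\delta$.
\end{enumerate}
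\end{lemma}

\begin{proof}
1. By inner regularity we may assume that $F$ is compact. Let $\sigma=\inf\{u:C_u\geq s,\ X_u\in F\}$. If $\sigma<\infty$, then $X_\sigma\in F$, and $C_\sigma/s\geq v_Q$ by \eqref{YZ}. We have
\[
\Pi(F)=\frac1t\,\E_x\int_\sigma^\infty\e^{-u/t-C_u/s}1_F(X_u)\d u\leq\E_x\big[\e^{-C_\sigma/s}R_t(X_\sigma,F);\sigma<\infty\big]
\]
by the strong Markov property. The claim follows.

2. The process $Y$ has brackets $2a_v\d v$ and drift $b_v\d v$, where $a$ is bounded and $|b|\lesssim\sqrt s$. By Proposition \ref{prop-LLT} and bounded convergence, $\E_x\int_0^\infty\e^{-v}|a_v-\mathrm{Id}|\d v\to0$.

Let $\chi$ be a smooth non-decreasing function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Let $w\geq0$ be smooth and compactly supported, with $w\geq1$ on $\overline Q$. It\^o's formula for $\e^{-v}\chi(v)w(Y_v)$ up to time $v_Q$ gives
\begin{equation}\label{Ito}
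\hit(Q)\leq\E_x\int_{1/2}^\infty\e^{-v}\Big(\chi'w+\chi\tr(a_v\nabla^2w)+\chi\,b_v\cdot\nabla w\Big)_+(Y_v)\d v.
\end{equation}
It suffices to take $w$ supported in $3Q$, with $w+|\nabla w|+|\nabla^2w|\lesssim\delta^{-2}$.

3. Let $w_0$ be the convolution of $\log_+(1/|z|)/\log(1/(2\delta))$ with a mollifier supported in the disc of radius $\delta$. Then $w_0\geq1$ on this disc and $\int(w_0+(\Delta w_0)_+)\d z\lesssim1/\log(1/\delta)$. Use \eqref{Ito} with $w_0$ translated to the centre of $Q$. As $k\to\infty$, we may replace $a$ by $\mathrm{Id}$, $b$ by $0$ and $\theta$ by $G_*\d z$, with an error which tends to $0$ uniformly in $Q$. We conclude since $G_*$ is bounded.
\end{proof}

We can now prove a local criterion which implies the first part of Theorem \ref{main2}.

\begin{thm}\label{thm-crit}
Let $d>0$ and $t_k\to0$. Let $\Lambda$ be the set of points $x$ for which there are $\kappa\in(0,1)$ and Borel sets $S_k$ of finite measure such that, for all large $k$,
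\begin{equation}\label{cond}
R_{t_k}(x,S_k)\geq\kappa,\qquad\mu(S_k)p_u(y,y)\leq\kappa^{-1}(t_k/u)^{d/2}\quad\text{for }y\in S_k,\ 0<u\leq t_k.
\end{equation}
Then $r\leq\max\{1,d\}$ at $\nu$-almost every point of $\Lambda$.
\end{thm}

\begin{proof}
Let $n>\max\{1,d\}$ be an integer and let $f\in\sD^n$. It suffices to show that a point $x\in\Omega(f)$ as above cannot belong to $\Lambda$. Suppose that it does, and write $S=S_k$. Condition \eqref{cond} becomes weaker as $d$ increases. So we may assume either that $n\geq3$ and $2<d<n$, or that $n=2$ and $d<2$.

Let $y\in S$, $F\subset S$ and $\beta=\mu(F)/\mu(S)$. Since $p_u(y,z)^2\leq p_u(y,y)p_u(z,z)$ and the diagonal decreases with $u$, we have
\begin{equation}\label{return}
R_t(y,F)\leq\int_0^\infty\e^{-v}\min\big\{1,\kappa^{-1}\beta\max\{1,v^{-d/2}\}\big\}\d v\lesssim\beta^{\min\{1,2/d\}}.
\end{equation}
Partition $\R^n$ into cubes $Q$ of side $\delta\leq1/4$. Put $\beta_Q=\mu(S\cap Z^{-1}(Q))/\mu(S)$, so that $\sum_Q\beta_Q=1$. By \eqref{mass}, Lemma \ref{lem-hit} and \eqref{return},
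\[
1\lesssim\Pi(S)\lesssim\sum_Q\beta_Q^{\min\{1,2/d\}}\hit(Q).
\]
If $n=2$, the right-hand side is at most $\sup_Q\hit(Q)$. Letting $k\to\infty$, we get $1\lesssim1/\log(1/\delta)$, which is false for small $\delta$.

If $n\geq3$, put $p=d/(d-2)$. H\"older's inequality and Lemma \ref{lem-hit} give
\[
1\lesssim\sum_Q\hit(Q)^p\lesssim\delta^{-2p}\sup_Q\theta(3Q)^{p-1}\sum_Q\theta(3Q)\lesssim\delta^{-2p}\sup_Q\theta(3Q)^{p-1}.
\]
By \eqref{thetaTV}, we have $\limsup_k\sup_Q\theta(3Q)\lesssim\delta^n$. Hence
\[
1\lesssim\delta^{n(p-1)-2p}=\delta^{2(n-d)/(d-2)},
\]
which is again false for small $\delta$.
\end{proof}

\begin{lemma}\label{lem-S}
Suppose that $p_{4t}(x,x)\geq c\,\Phi(4t)$ and that $\Phi(u)\leq K(t/u)^{d/2}\Phi(4t)<\infty$ for $0<u\leq t$. Then there is a set $S$ with $\mu(S)\leq2/(c\,\Phi(4t))$ which satisfies \eqref{cond} at time $t$, with $\kappa$ depending only on $c$ and $K$.
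\end{lemma}

\begin{proof}
Let $q(y)=t^{-1}\int_t^{2t}p_u(x,y)\d u$. Then $\int q\d\mu\leq1$, $q\leq K\Phi(4t)$ and $\int q^2\d\mu\geq c\,\Phi(4t)$. Put $S=\{q\geq c\,\Phi(4t)/2\}$. The bound on $\mu(S)$ follows from Markov's inequality, and it implies the second condition in \eqref{cond}. Moreover $\int_Sq^2\d\mu\geq c\,\Phi(4t)/2$. Hence $R_t(x,S)\geq\e^{-2}\int_Sq\d\mu\geq\e^{-2}c/(2K)$.
\end{proof}

\begin{cor}\label{cor-hom}
If $p_t(x,x)\gtrsim\Phi(t)$ uniformly in $x$ and $0<t\leq1$, then $\dm\leq\max\{1,\dCV\}$.
\end{cor}

\begin{proof}
Let $d>\dCV$. The positive function $u^{d/2}\Phi(u)$ tends to $0$ with $u$. Choose $4t_k\in(0,1/k]$ at which it exceeds half of its supremum over $(0,1/k]$. Then Lemma \ref{lem-S} applies at every point and at every time $t_k$, with $K=2^{d+1}$. So $\dm\leq\max\{1,d\}$ by Theorem \ref{thm-crit}.
\end{proof}

This proves the first part of Theorem \ref{main2}, since $\dCV=d$ there.

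\section{The case of equality}\label{sec-eq}

In this section $n\geq3$ and \eqref{CV} holds with $d=n$. We keep $f\in\sD^n$ and its energy clock. For a finite measure $\sigma$ on $\Omega$, let $[\sigma]$ be the density of the absolutely continuous part of $f_*\sigma$. We first show that the Sobolev inequality passes to the fibres of $f$.

\begin{lemma}\label{lem-fibre}
For every Borel set $W$ with $\mu(W)<\infty$, we have $[\mu|_W]^{(n-2)/n}\lesssim[\omega|_W]$ almost everywhere on $\R^n$, with a constant independent of $W$.
\end{lemma}

\begin{proof}
Let $g\in\cF$ be continuous with compact support and $0\leq g\leq1$. Put $p=2n/(n-2)$. Let $w$ be a smooth function equal to $1$ on $B(z,\delta)$ and supported in $B(z,2\delta)$, with $|\nabla w|\lesssim1/\delta$. We apply \eqref{Sob} to $g\cdot(w\circ f)$. The Leibniz and chain rules give
\[
f_*(g^p\mu)(B(z,\delta))^{(n-2)/n}\lesssim\delta^{-2}f_*(g^2\omega)(B(z,2\delta))+f_*\big(\Gamma(g,g)+g^2\mu\big)(B(z,2\delta)).
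\]
Divide by $\delta^{n-2}$ and let $\delta\to0$. For almost every $z$ the last term is $O(\delta^n)$, and we obtain $[g^p\mu]^{(n-2)/n}\lesssim[g^2\omega]$.

By regularity of the form, such functions $g$ approximate $1_W$ in $\L^1(\mu+\omega)$. The map $\sigma\mapsto[\sigma]$ is contractive into $\L^1(\R^n)$. So we can pass to the limit almost everywhere along a subsequence.
\end{proof}

\begin{thm}\label{thm-ac}
Suppose that $p_t(x,x)\approx t^{-n/2}$ uniformly in $x$ and $0<t\leq1$, where $n\geq3$ is an integer. Then $\nu|_{\Omega_n}$ is absolutely continuous with respect to $\mu$.
\end{thm}

\begin{proof}
Suppose not. Then for some $f\in\sD^n$, the set $\Omega(f)\cap\{\ell=0\}$ has positive $\omega$-measure. Fix a sequence $t_k\to0$. Choose a point $x$ in this set for which Proposition \ref{prop-LLT} and Lemma \ref{lem-clock} hold, as well as Lemma \ref{lem-diff} for the measure $1_{\{\ell>0\}}\omega$. We use the notation of Section \ref{sec-ineq}. The last condition and dominated convergence give
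\begin{equation}\label{offset}
\frac1s\,\E_x\int_0^\infty\e^{-C_u/s}1_{\{\ell>0\}}(X_u)\d C_u\to0.
\end{equation}

\emph{Step 1: a measure with mass bounded below.} Lemma \ref{lem-S} provides sets $S$ with $\mu(S)\lesssim t^{n/2}$ and $R_t(x,S)\geq\kappa$. So $\Pi(S)\gtrsim1$ by \eqref{mass}. As in \eqref{return}, the uniform upper bound on the heat kernel gives
\begin{equation}\label{return2}
R_t(y,F)\lesssim\big(t^{-n/2}\mu(F)\big)^{2/n}\qquad\text{for all }y\text{ and all }F\subset S.
\end{equation}
Since $\Pi\leq R_t(x,\cdot)$, we can write $\Pi=g\mu$. Put
\[
W=\{y\in S:\ell(y)>0,\ g(y)\geq c_0t^{-n/2}\},\qquad\pi=t^{-n/2}Z_*(\mu|_W).
\]
The set $\{\ell=0\}$ is $\mu$-null. So if $c_0>0$ is small enough, independently of $k$, we have $\Pi(W)\gtrsim1$. By \eqref{return2} with $y=x$, it follows that $\pi(\R^n)\gtrsim1$. We will show that $\pi(\R^n)\to0$.

\emph{Step 2: up to a small error, $\pi$ has a bounded density.} Let $Q$ be a cube of side $\delta\leq1$. By Lemma \ref{lem-hit} and \eqref{return2},
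\[
c_0\pi(Q)\leq\Pi(W\cap Z^{-1}(Q))\lesssim\pi(Q)^{2/n}\delta^{-2}\theta(3Q).
\]
Let $e=|\theta-G_*\d z|$, so that $\norm{e}\to0$. Since $G_*$ is bounded, we deduce that
\begin{equation}\label{cube}
\frac{\pi(Q)}{|Q|}\lesssim\Big(\frac{\theta(3Q)}{|Q|}\Big)^{n/(n-2)}\lesssim\Big(1+\frac{e(3Q)}{|Q|}\Big)^{n/(n-2)}.
\end{equation}
Take $k$ so large that $\norm{e}<1$. Let $O$ be the union of the maximal dyadic cubes $Q_j$ such that $e(3Q_j)>|Q_j|$. These cubes have side less than $1$, and the Hardy-Littlewood maximal inequality gives $|O|\lesssim\norm{e}$. Applying \eqref{cube} to the parent of $Q_j$, we get $\pi(Q_j)\lesssim|Q_j|$. Hence $\pi(O)\lesssim\norm{e}$.

Every dyadic cube $Q$ of side at most $1$ which meets $\R^n\setminus O$ satisfies $\pi(Q)\lesssim|Q|$, again by \eqref{cube}. So on $\R^n\setminus O$ the measure $\pi$ is absolutely continuous, with a density bounded independently of $k$.

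\emph{Step 3: this density is small.} Let $\vartheta$ be the density of the absolutely continuous part of $s^{-1}t^{1-n/2}Z_*(\omega|_W)$, and let $\pi'$ be that of $\pi$. With $J=\sqrt{\det\gamma(x)}$ and $z'=f(x)+(s\gamma(x))^{1/2}z$, we have
\[
\pi'(z)=J\,(s/t)^{n/2}[\mu|_W](z'),\qquad\vartheta(z)=J\,(s/t)^{(n-2)/2}[\omega|_W](z').
\]
So Lemma \ref{lem-fibre} gives $\pi'\lesssim\vartheta^{n/(n-2)}$. Together with Step 2, we obtain
\[
\pi(\R^n)\lesssim\norm{e}+\int\min\{1,\vartheta^{n/(n-2)}\}\d z\leq\norm{e}+s^{-1}t^{1-n/2}\omega(W).
\]
On $W$ we have $\mathrm{d}\omega=\ell^{-1}\d\mu$. Using $\mathrm{d}u=\ell(X_u)\d C_u$, we find
\[
c_0t^{-n/2}\omega(W)\leq\int_W\ell^{-1}\d\Pi\leq\frac1t\,\E_x\int_0^\infty\e^{-C_u/s}1_W(X_u)\d C_u.
\]
By \eqref{offset}, it follows that $s^{-1}t^{1-n/2}\omega(W)\to0$. Hence $\pi(\R^n)\to0$, which contradicts Step 1.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main2}]
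Let $d>2$. If $\dm=d$, then $d$ is an integer $n\geq3$ and $\nu(\Omega_n)>0$. By Theorem \ref{thm-ac}, the energy measures are absolutely continuous on $\Omega_n$, so $\mu(\Omega_n)>0$. The remaining assertions follow from the last two parts of Theorem \ref{thm-vol}. Conversely, a chart of dimension $d$ with positive $\mu$-measure has positive $\nu$-measure, since $\gamma_f\neq0$ on it. So $\dm\geq d$, and equality follows from the first part.
\end{proof}

\section{Discussion in some classical contexts}\label{sec-ex}

\subsection{Elliptic operators}
Let $\Omega\subset\R^n$ be a bounded open set. Let $a$ be a locally bounded measurable symmetric matrix field with $a\geq c\,\mathrm{Id}$ for some $c>0$. Consider the closure of the form $\int\langle a\nabla g,\nabla g\rangle\d x$ on $\mathrm{C}_c^\infty(\Omega)$. It is asked in \cite[Section 9]{Arh22} whether both dimensions are always equal to $n$ for such operators. Here $r=n$ almost everywhere, and \eqref{CV} holds with $d=n$ by the Euclidean Nash inequality. So Theorem \ref{main1} gives Weyl's law, and $\ds=\dCV=n$.

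\subsection{Doubling spaces}
Theorem \ref{thm-crit} also applies when the diagonal of the heat kernel is not uniform. Suppose that $\Omega$ is a metric space whose balls have finite measure, with $\mu(B(x,R))\lesssim(R/R')^{\alpha}\mu(B(x,R'))$ for $0<R'\leq R$. Suppose that for some $\beta>0$ and $K\geq1$,
\[
p_t(x,x)\lesssim\frac{1}{\mu(B(x,t^{1/\beta}))},\qquad\P_x\big(X_t\in B(x,Kt^{1/\beta})\big)\gtrsim1,\qquad0<t\leq1.
\]
Then the sets $S_k=B(x,Kt_k^{1/\beta})$ satisfy \eqref{cond} with $d=2\alpha/\beta$. Hence $\dm\leq\max\{1,2\alpha/\beta\}$. In particular, for a conservative diffusion the upper sub-Gaussian estimate alone implies Hino's inequality, without any Poincar\'e inequality.

\subsection{A counterexample}

\begin{prop}\label{prop-ex}
For every $n\geq3$, there are a finite measure $\mu$ on $\T^n$ and a strongly local regular Dirichlet form on $\L^2(\mu)$ with $\ds=0$, $\dCV\leq2$ and $\dm=n$.
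\end{prop}

\begin{proof}
Let $\Theta$ be a countable dense subset of $\T=\R/\mathbb{Z}$. Let $\sigma$ be a probability measure on $\T$ which is the sum of $\frac12\d x$ and of positive masses at all points of $\Theta$. For smooth $g$, put
\[
\cE(g,g)=\sum_{i=1}^n\int|\partial_ig|^2\d x_i\prod_{j\neq i}\d\sigma(x_j).
\]
Let $\cF$ be the completion for the norm $(\cE(g,g)+\norm{g}_{\L^2(\sigma^n)}^2)^{1/2}$. A Cauchy sequence has a subsequence which converges in $\mathrm{H}^1(\T)$, hence uniformly, on $\sigma^{n-1}$-almost every line parallel to an axis. So $\cF$ embeds in $\L^2(\sigma^n)$, and its elements agree $\sigma$-almost everywhere with a continuous function on almost every such line.

Therefore, if $g\in\cF$ vanishes $\sigma^n$-almost everywhere on $\T^{i-1}\times\Theta^{n-i+1}$, it does so on $\T^i\times\Theta^{n-i}$. By induction, $g$ is determined by its values on $\Theta^n$.

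Enumerate $\Theta^n=\{z_1,z_2,\ldots\}$, put $w_k=\sigma^n(\{z_k\})$, and define $\mu=\sum_k\e^{-k}w_k^k\delta_{z_k}\leq\sigma^n$. The Poincar\'e inequality on $\T$ tensorizes and gives $\mathrm{Var}_{\sigma^n}(g)\leq\cE(g,g)$. Comparing the mean of $g$ with $g(z_1)$, we deduce
\begin{equation}\label{equiv}
\norm{g}_{\L^2(\sigma^n)}^2\lesssim\cE(g,g)+\norm{g}_{\L^2(\mu)}^2.
\end{equation}
So $(\cE,\cF)$ is closed on $\L^2(\mu)$. The smooth functions form a core on which the form is Markovian and strongly local. Hence it is a strongly local regular Dirichlet form. On $(\T\setminus\Theta)^n$, the energy measure of a smooth function is $2^{1-n}|\nabla g|^2\d x$. The rank is at most $n$ by the chain rule, so $\dm=n$.

Since $|g(z_k)|\leq w_k^{-1/2}\norm{g}_{\L^2(\sigma^n)}$ and $\sum_k\e^{-k}w_k^{k-q/2}<\infty$, we have $\norm{g}_{\L^q(\mu)}\lesssim\norm{g}_{\L^2(\sigma^n)}$ for every $q<\infty$. By \eqref{equiv}, inequality \eqref{Sob} holds for every $d>2$, so $\dCV\leq2$. Finally, if $g$ vanishes at $z_1,\ldots,z_k$, then $\norm{g}_{\L^2(\mu)}^2\leq\e^{-k}\norm{g}^2_{\L^2(\sigma^n)}$. By \eqref{equiv} and the min-max principle, the eigenvalues of $A$ grow at least exponentially. So $\ds=0$.
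\end{proof}

\section{Future directions and open questions}\label{sec-open}

\paragraph{The metric} Our charts are only measurable. We do not know whether, under the hypotheses of the third part of Theorem \ref{main1} and with absolutely continuous energy measures, they can be chosen bi-Lipschitz for the Connes distance.

\paragraph{Dimension two} The proof of Theorem \ref{thm-ac} uses $n\geq3$. The conformal invariance of planar Brownian motion suggests that for $n=2$ one can only hope to reconstruct a conformal structure.

\paragraph{Noncommutative algebras} Our arguments use sample paths and apply only to commutative algebras. It would be interesting to find an analogue of the rank for a Dirichlet form on a finite von Neumann algebra which is bounded by the completely bounded local Coulhon-Varopoulos dimension, and for which equality implies Weyl's law.

\end{document}
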